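# Virtually special hyperbolic groups are fully residually alternating

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a non-elementary, virtually special hyperbolic group with no non-trivial finite normal subgroup. We prove that for every finite set $F\subset G\setminus\{1\}$ and every sufficiently large $n$, some epimorphism $G\to\mathrm{Alt}(n)$ kills no element of $F$. This solves a problem of Caprace. The same conclusion holds for all lattices in $\mathrm{Isom}(\mathbb H^3)$. We also prove that every finitely generated Coxeter group that is not virtually abelian maps onto all but finitely many alternating groups.

## 1. Introduction

A group $G$ is *fully residually alternating* if every finite subset of $G\setminus\{1\}$ misses the kernel of some epimorphism onto a finite alternating group. A group is *virtually special* if it has a finite-index subgroup that is the fundamental group of a compact special cube complex [HW08]. Caprace posed the following problem.

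> **Problem** [Ca, Problem 5.19(i)]. Is every non-elementary virtually special hyperbolic group with no non-trivial finite normal subgroup fully residually finite simple? Is it fully residually alternating?

### Previous results

The strongest earlier results that I know of are these.

- Free groups are residually alternating (Katz and Magnus [KM]). Wilton [Wil] showed that their finitely generated subgroups of infinite index can be separated from finite sets in alternating quotients.
- Buran [Bu] proved the corresponding statements for closed orientable hyperbolic surface groups, and for convex-cocompact subgroups of irreducible right-angled Artin and Coxeter groups, with some exceptions.
- Hyperbolic 3-manifold groups are residually simple (Long and Reid [LR]). The quotients used are groups $\mathrm{PSL}_2$ over finite fields.
- Higman conjectured that every finitely generated non-elementary Fuchsian group maps onto all but finitely many alternating groups. Everitt [Ev] proved this, following work of Conder [Co] and others. Liebeck and Shalev [LS] gave a quantitative proof.
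- In dimension three, Conder, Martin and Torstensson [CMT] proved Higman's property for the lattice of minimal covolume.

Alternating quotients of a finite-index subgroup do not suffice. For example, $F_2\wr C_2$ is virtually special and virtually maps onto every alternating group, but it has no quotient $\mathrm{Alt}(n)$ with $n\ge5$.

### New results

For a finite set $F\subset G$, let $a_n(G,F)$ be the number of normal subgroups $K\lhd G$ with $G/K\cong\mathrm{Alt}(n)$ and $K\cap F=\emptyset$. Call $G$ **alternating-rich** if, for every finite set $F$ of elements that each have infinite normal closure, there is $c>0$ such that
$$a_n(G,F)\ge (n!)^c\quad\text{for all sufficiently large }n. \tag{1}$$
The set $F$ may be empty. If $G$ has no non-trivial finite normal subgroup, then $F$ may be any finite subset of $G\setminus\{1\}$. A $d$-generator group satisfies $a_n(G,F)\le(n!)^d$, so (1) is optimal up to the value of $c$.

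**Theorem A.** *The following groups are alternating-rich:*

1. *non-elementary virtually special hyperbolic groups;*
2. *more generally, virtually special groups that are not virtually cyclic and are hyperbolic relative to finitely many proper subgroups;*
3. *irreducible Coxeter groups of finite rank that are neither finite nor affine.*

Torsion is allowed throughout.

**Corollary B.**

1. *Both questions in Caprace's problem have a positive answer.*
2. *Every lattice in $\mathrm{Isom}(\mathbb H^3)$ is fully residually alternating. For every sufficiently large $n$ it maps onto $\mathrm{Alt}(n)$ with torsion-free kernel.*
3. *A finitely generated Coxeter group is either virtually abelian or maps onto all but finitely many alternating groups.*

Theorem A rests on an algebraic criterion. By a *crystallographic group* we mean a subgroup $Q\le\mathbb Q^d\rtimes\mathrm{GL}_d(\mathbb Z)$, with $d\ge1$, whose translation subgroup is $\mathbb Z^d$ and has finite index. Given $\pi:G\to Q$ and a $Q$-module $M$, a *derivation* is a map $\delta:G\to M$ with $\delta(gh)=\delta(g)+\pi(g)\delta(h)$.

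**Theorem C.** *Let $G$ be finitely presented, and let $\pi:G\to Q$ be an epimorphism onto a crystallographic group. Suppose that some derivation $G\to\mathbb ZQ$ does not vanish on $\ker\pi$. Then for every finite $F\subset G\setminus\ker\pi$ there is $c>0$ for which (1) holds.*

**Corollary D.** *Every finitely presented group of deficiency at least two maps onto all but finitely many alternating groups.*

### The method

The starting point is an idea of Xia, Zhang and Zhou [XZZ], who developed a suggestion of Spiga in their work on half-arc-transitive graphs. In effect, they construct alternating quotients of an HNN extension of a finite group. They fix a standard action of the finite group and leave the permutation representing the stable letter undetermined, subject to the relations. They then use different parts of this freedom to remove different obstructions to being alternating.

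Our groups need not split, so we must first create the undetermined generator. Section 2 maps $G$ onto a group generated by $Q$ and a finite group $A$, subject only to finitely many commutation relations. Truncating the presentation of a wreath product in this way goes back to Baumslag's work on large groups [Ba]; see also [CK, GT].

Section 3 fixes a standard action of $Q$ and treats the action of $A$ as the parameter. One part of it gives transitivity, much as in Higman's joining of coset diagrams [Co]. A second part forces the alternating group, and a third gives the count. Sections 4 and 5 obtain the hypothesis of Theorem C from the hyperplanes of a cube complex.

All actions are on the left.

## 2. Wreath product quotients

In this section and the next, $G,\pi,Q$ and the derivation $\delta$ are as in Theorem C, and $N=\ker\pi$.

For a group $A$, let $A^{(Q)}$ be the group of finitely supported functions $Q\to A$. The wreath product is $A\wr Q=A^{(Q)}\rtimes Q$, where $(q\cdot f)(y)=f(q^{-1}y)$. For a finite set $B\subset Q\setminus\{1\}$, put
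$$\Lambda_B(A)=(A*Q)\big/\big\langle\!\big\langle\,[a,ba'b^{-1}] : a,a'\in A,\ b\in B\,\big\rangle\!\big\rangle .$$

**Lemma 2.1.** *Every homomorphism $\theta:G\to A\wr Q$ lifts to $\theta_B:G\to\Lambda_B(A)$ for all sufficiently large $B$. Given finitely many pairs $(g,w)\in G\times(A*Q)$ such that $w$ represents $\theta(g)$, we can arrange that each $w$ represents $\theta_B(g)$. In particular, if $A$ is finite and $\theta$ is onto, then $\theta_B$ can be taken to be onto.*

*Proof.* The kernel of $A*Q\to A\wr Q$ is the directed union of the kernels of the maps $A*Q\to\Lambda_B(A)$. Lift the images of the generators of $G$ to $A*Q$. The relators of $G$ and the prescribed equalities give finitely many elements of that union, and they all die in $\Lambda_B(A)$ for large $B$. For the last claim, let $w$ run over a finite generating set of $A*Q$. ∎

**Proposition 2.2.** *For every sufficiently large prime $m$, the map $\pi$ lifts to an epimorphism $G\to\mathrm{Alt}(m)\wr Q$.*

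*Proof.* Choose $z\in N$ with
$$\delta(z)=\sum_{x\in S}e_xx,$$
where $S\subset Q$ is finite and non-empty and every $e_x$ is non-zero. The map $g\mapsto(\delta(g),\pi(g))$ is a homomorphism $G\to\mathbb Z\wr Q$. Write $\mathbb Z=\langle a\rangle$. By Lemma 2.1 there are a finite set $B\supset S^{-1}S\setminus\{1\}$ and a lift $\theta_B:G\to\Lambda_B(\mathbb Z)$ with
$$\theta_B(z)=\prod_{x\in S}xa^{e_x}x^{-1}.$$

Choose a translation $t\in Q$ outside $B\cup B^{-1}\cup\{1\}$ whose vector is fixed by no non-trivial linear part of an element of $Q$. This excludes only finitely many points and finitely many proper subspaces.

Fix an odd prime $p>\max|e_x|$. Let $m\ge p+3$ be prime, and put $A=\mathrm{Alt}(m)$. Let $\varphi\in A^{(Q)}$ be supported on $\{1,t\}$, with $\varphi(1)$ a $p$-cycle and $\varphi(t)$ an $m$-cycle. For $b\in B$, the supports of $\varphi$ and $b\cdot\varphi$ are disjoint. Hence $a\mapsto\varphi$, together with the identity on $Q$, defines a homomorphism $\Lambda_B(\mathbb Z)\to A\wr Q$.

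Let $\psi:G\to A\wr Q$ be its composite with $\theta_B$, and put $M=\psi(N)\le A^{(Q)}$. We must prove that $M=A^{(Q)}$.

Let $f=\psi(z)$. The sets $\{x,xt\}$, for $x\in S$, are pairwise disjoint. Therefore
$$f(y)\text{ is a $p$-cycle for }y\in S,\quad\text{an $m$-cycle for }y\in St,\quad\text{and trivial otherwise.} \tag{2}$$

Let $\mathrm{ev}_y:M\to A$ be evaluation at $y\in Q$, and let $K_y$ be its kernel. If $\pi(g)=q$, then conjugation by $\psi(g)$ preserves $M$ and takes $K_y$ to $K_{qy}$. It also shows that $\mathrm{ev}_y(M)$ and $\mathrm{ev}_{qy}(M)$ are conjugate in $A$.

*Each $\mathrm{ev}_y$ is onto.* By (2) and this conjugacy, $\mathrm{ev}_y(M)$ contains an $m$-cycle and a $p$-cycle. It is transitive of prime degree, hence primitive. By Jordan's theorem [DM, Theorem 3.3E], a primitive group of degree $m$ containing a $p$-cycle, with $p\le m-3$ prime, contains $\mathrm{Alt}(m)$.

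*The kernels $K_y$ are distinct.* The relation $K_y=K_{y'}$ is invariant under left translation. Its classes are therefore the left cosets of a subgroup $E\le Q$. If $K_y=K_{y'}$, then $f(y)$ and $f(y')$ have the same order. So (2) gives $SE=S$ and $StE=St$.

Thus $E$ and $tEt^{-1}$ both lie in the finite group $\{q\in Q:Sq=S\}$. This group fixes a point $v\in\mathbb Q^d$, so $E$ fixes both $v$ and $t^{-1}v$. The linear part of each element of $E$ therefore fixes the vector of $t$, and is trivial. Since $E$ also fixes a point, $E=1$.

*Conclusion.* A group with finitely many distinct normal subgroups whose quotients are non-abelian simple maps onto the product of those quotients. Hence the restriction map $M\to A^\Sigma$ is onto for every finite $\Sigma\subset Q$.

Take $\Sigma=S\cup St$ and $y\in\Sigma$. Choose $f'\in M$ that is trivial on $\Sigma\setminus\{y\}$ and such that $f'(y)$ does not commute with $f(y)$. Then $[f,f']$ has support exactly $\{y\}$. So $M$ meets the copy of $A$ at $y$ non-trivially. This intersection is normal in that copy because $\mathrm{ev}_y$ is onto, so $M$ contains the whole copy. Conjugating by $\psi(G)$ gives all the other copies. ∎

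**Corollary 2.3.** *There are distinct primes $k,m>\max(d,4)$ and a finite set $B\subset Q\setminus\{1\}$ such that $\pi$ lifts to an epimorphism*
$$G\to\Lambda_B\big(\mathrm{Alt}(k)\times\mathrm{Alt}(m)\big).$$

*Proof.* Apply Proposition 2.2 to two large primes $k\neq m$. Together, the two maps give a homomorphism $G\to(\mathrm{Alt}(k)\times\mathrm{Alt}(m))\wr Q$. The image of $N$ is a subdirect product of $\mathrm{Alt}(k)^{(Q)}$ and $\mathrm{Alt}(m)^{(Q)}$.

Every quotient of $\mathrm{Alt}(k)^{(Q)}$ is a direct sum of copies of $\mathrm{Alt}(k)$, and likewise for $m$. So the two groups have no common non-trivial quotient. By Goursat's lemma the image of $N$ is their full product. Now apply Lemma 2.1. ∎

## 3. Proof of Theorem C

Take $k,m,B$ from Corollary 2.3. Put $A=\mathrm{Alt}(k)\times\mathrm{Alt}(m)$ and $\Lambda=\Lambda_B(A)$.

Call a subset $T$ of a $Q$-set $\Omega$ *separated* if $bT\cap T=\emptyset$ for all $b\in B$. If $T$ is separated, then **any** action of $A$ on $\Omega$ supported in $T$ combines with the action of $Q$ to give an action of $\Lambda$. Indeed, $A$ and $bAb^{-1}$ then have disjoint supports.

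Write the image in $\Lambda$ of each $f\in F$ in the form
$$\Big(\prod_j q_ja_jq_j^{-1}\Big)\pi(f),\qquad q_j\in Q,\ a_j\in A. \tag{3}$$
Let $Z\subset Q$ be the finite set of all the $q_j$ that occur.

### Step 1: the action of $Q$

The translation parts of the elements of $Q$ have a common denominator. For every large prime $\ell$, reduction modulo $\ell$ therefore gives an affine action of $Q$ on $P=\mathbb F_\ell^d$. It is transitive, because it includes all translations. Any given $q\ne1$ acts non-trivially once $\ell$ is large, and then it fixes at most $\ell^{d-1}$ points.

For all sufficiently large primes $\ell\equiv1\pmod4$, the following hold.

**(a)** *$Q$ acts on $P$ by even permutations.*

Translations and transvections have odd order, and they generate $\mathbb F_\ell^d\rtimes\mathrm{SL}_d(\mathbb F_\ell)$. Linear parts of elements of $Q$ have determinant $\pm1$. Finally, $\mathrm{diag}(-1,1,\dots,1)$ is a square in $\mathrm{GL}_d(\mathbb F_\ell)$, so it is even.

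**(b)** *There is a separated set $T_P\subsetneq P$ of $s=k+2m$ points, the first $k$ of which span $P$ affinely.*

Choose the points one at a time. Avoid the fixed points of elements of $B$, the earlier points, and the images of the earlier points under $B\cup B^{-1}$. Also avoid the affine span of the earlier points as long as it is proper. At most $(|B|+1)\ell^{d-1}+(2|B|+1)s<\ell^d$ points are excluded at each stage, and $k\ge d+1$.

**(c)** *For each $f\in F$ there is $\omega\in P$ with $\pi(f)\omega\ne\omega$ and $\pi(f)\omega\notin ZT_P$.*

Since $\pi(f)\neq1$, at most $\ell^{d-1}+|Z|s<\ell^d$ points fail.

Fix two such primes $\ell_1<\ell_2$. Every sufficiently large $n$ is a non-negative integer combination of the coprime numbers $\ell_1^d$ and $\ell_2^d$. So there is a $Q$-set
$$\Omega=P_1\sqcup\dots\sqcup P_r,\qquad|\Omega|=n,\qquad r\ge n/\ell_2^d,$$
in which each $P_i$ is a copy of one of the two affine spaces. The set $T=\bigcup_iT_{P_i}$ is separated.

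### Step 2: the action of $A$

Write $T_{P_i}=U_i\sqcup C_i\sqcup D_i$, where $U_i$ consists of the first $k$ points and $|C_i|=|D_i|=m$. Pick $c_i\in C_i$, and put
$$C_i'=(C_i\setminus\{c_i\})\cup\{c_{i+1}\},$$
with indices modulo $r$. Let $\mathcal D$ be any partition of $\bigcup_iD_i$ into sets of size $m$.

Let $\mathrm{Alt}(k)$ act naturally on $U_1$ and trivially elsewhere. Let $\mathrm{Alt}(m)$ act naturally on each $C_i'$ and on each member of $\mathcal D$, and trivially elsewhere. These two actions have disjoint supports contained in $T$. We obtain a homomorphism
$$\rho_{\mathcal D}:\Lambda\to\mathrm{Sym}(\Omega).$$
Let $R$ be its image. By (a), and because $A$ is perfect, $R\le\mathrm{Alt}(\Omega)$. The sets $C_i'$ link the $Q$-orbits, so $R$ is transitive.

By (3) and (c), the image of $f\in F$ sends some point $\omega$ to $\pi(f)\omega\neq\omega$. So no element of $F$ is killed.

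### Step 3: the image is alternating

Let $Y\supset U_1$ be a subset of $\Omega$ that is maximal subject to $\mathrm{Alt}(Y)\le R$. The alternating groups on two intersecting sets, each of size at least three, generate the alternating group on their union. Hence every $x\in R$ with $xY\cap Y\ne\emptyset$ preserves $Y$.

This applies to each translation in $Q$ that takes one point of $U_1$ to another. By (b), these translations generate a group transitive on $P_1$. Thus $Y\supset P_1$.

Now $Q$ preserves $Y$ because it preserves $P_1$, and $A$ preserves $Y$ because it fixes the points of $P_1\setminus T$. By transitivity $Y=\Omega$. So $R=\mathrm{Alt}(\Omega)$.

### Step 4: counting

Arrange the $rm$ points of $\bigcup_iD_i$ in $m$ columns of length $r$. There are $(r!)^{m-1}$ partitions $\mathcal D$ whose members meet each column once. They give distinct homomorphisms $\rho_{\mathcal D}$, since the orbits of $\mathrm{Alt}(m)$ differ.

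For $n\ge7$, two of these epimorphisms with the same kernel are conjugate by an element of $\mathrm{Sym}(\Omega)$. That element commutes with the fixed action of $Q$, so it is determined by the image of one point in each $P_i$. There are at most $n^r$ such elements.

Since $G$ maps onto $\Lambda$, while $m\ge5$ and $n\le\ell_2^dr$, for large $n$ we have
$$a_n(G,F)\ \ge\ \frac{(r!)^{4}}{n^r}\ \ge\ n^r\ \ge\ (n!)^{1/\ell_2^d}.$$
This proves Theorem C. ∎

**Proof of Corollary D.** Suppose that $G$ has $j$ generators and at most $j-2$ relators. Then there is an epimorphism $\pi:G\to\mathbb Z$. Derivations $G\to\mathbb Z[t^{\pm1}]$ are the solutions of at most $j-2$ homogeneous linear equations in $j$ unknowns. So they form a module of rank at least two. Those that vanish on $\ker\pi$ factor through $\mathbb Z$ and form a module of rank one. Hence Theorem C applies. ∎

## 4. Derivations from cube complexes

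We use standard facts on CAT(0) cube complexes. Hyperplanes of a special complex are embedded, and we require them to be two-sided. When there are finitely many hyperplanes, two-sidedness can always be achieved in a finite cover.

Throughout this section, $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex $X$, and a finite-index subgroup $\Gamma_0\lhd\Gamma$ acts freely with special quotient.

Two hyperplanes *meet* if they are equal or cross. The *contact graph* $\mathcal CX$ has the hyperplanes as vertices, two being adjacent when their carriers intersect. In this section, *loxodromic* refers to the action on $\mathcal CX$. A subgroup of $\Gamma$ is *convex* if it acts cocompactly on a non-empty convex subcomplex. Hyperplane stabilisers are convex, since they act cocompactly on the carriers.

We use four published results.

- **(F1)** The graph $\mathcal CX$ is hyperbolic [Hag], and $\Gamma$ acts on it acylindrically [BHS, Proposition B and Theorem D].
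- **(F2)** Suppose that a group which is not virtually cyclic acts acylindrically on a hyperbolic space and contains a loxodromic element. Then it contains a non-abelian free group, and each of its infinite normal subgroups contains a loxodromic element [Os16, Theorem 1.1 and §7].
- **(F3)** If $K_1,K_2,K_3\le\Gamma$ are convex, then $K_1K_2K_3$ is closed in the profinite topology [Sh]. It suffices to know this for $\Gamma_0$, since such a product is a finite union of translates of products of three convex subgroups of $\Gamma_0$.
- **(F4)** If an automorphism of $X$ fixes no vertex, and none of its powers exchanges the two sides of a hyperplane, then it translates a combinatorial geodesic line [Hgl]. This applies to every non-trivial element of $\Gamma_0$.

**Theorem 4.1.** *Let $G\le\Gamma$ be finitely presented and not virtually cyclic. If $G$ contains a loxodromic element, then $G$ is alternating-rich.*

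Let $\mathcal H$ be the set of half-spaces of $X$, and fix a vertex $o$. For vertices $x,y$, put
$$c(x,y)=\sum_{h\in\mathcal H}\big(\mathbf 1_h(y)-\mathbf 1_h(x)\big)\,h\ \in\mathbb Z\mathcal H .$$
This sum is finite, and $\delta(g)=c(o,go)$ is a derivation $\Gamma\to\mathbb Z\mathcal H$. If a function $w:\mathcal H\to\mathbb Q$ is invariant under a subgroup $L$, and we extend it linearly, then $w\circ\delta$ is a homomorphism on $L$.

The next lemma is related to the wall projection results of Haglund–Wise and Shepherd; see [Sh]. We need the homomorphism to be a weighted count of half-spaces, so we construct it directly.

**Lemma 4.2.** *Let $g\in\Gamma$ be loxodromic. There are a finite-index subgroup $L\lhd\Gamma$ and an $L$-invariant function $w:\mathcal H\to\mathbb Q$ such that the homomorphism $\chi=w\circ\delta:L\to\mathbb Q$ vanishes on $L\cap\mathrm{Stab}(I)$ for every hyperplane $I$, but does not vanish on $L\cap\langle g\rangle$.*

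*Proof.* Replace $g$ by a power lying in $\Gamma_0$. By (F4) it translates a combinatorial geodesic $\gamma$.

*Step 1: $\langle g\rangle$ is convex.* Let $I_i$, for $i\in\mathbb Z$, be the successive hyperplanes crossed by $\gamma$. Let $I_i^+$ be the side of $I_i$ containing the forward end of $\gamma$. The $I_i$ form finitely many $\langle g\rangle$-orbits, and $g$ is loxodromic. So there is $D$ such that $I_i$ and $I_j$ are disjoint whenever $j-i\ge D$. In that case $I_j^+\subset I_i^+$.

Only the $I_i$ cross the combinatorial convex hull of $\gamma$. For a vertex $y$ of the hull, let $j$ be the largest index with $y\in I_j^+$. Then $y\in I_i^+$ for all $i\le j-D$. So at most $D$ hyperplanes separate $y$ from the first vertex of $\gamma$ in $I_j^+$. Since $X$ is locally finite, $\langle g\rangle$ acts cocompactly on the hull.

*Step 2: two distant families of hyperplanes.* Put $J=I_0$. Choose $k>0$ such that $J'=g^kJ$ is at distance at least three from $J$ in $\mathcal CX$. Consider the sets
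$$\Sigma_1=\{x\in\Gamma:\text{some hyperplane meets both $J$ and $xJ'$}\},$$
$$\Sigma_2=\{x\in\Gamma: xJ\text{ crosses $\gamma$ and }xJ\notin\langle g\rangle J\}.$$
Neither contains $1$.

The hyperplanes meeting $J$ form finitely many $\mathrm{Stab}(J)$-orbits, and likewise for $J'$. Let $I$ and $I'$ run over representatives of these two finite sets of orbits. Then $x\in\Sigma_1$ if and only if $xu'I'=uI$ for some such $I,I'$ and some $u\in\mathrm{Stab}(J)$, $u'\in\mathrm{Stab}(J')$. Hence $\Sigma_1$ is a finite union of sets
$$\mathrm{Stab}(J)\,y\,\mathrm{Stab}(I')\,\mathrm{Stab}(J'),\qquad\text{where }yI'=I.$$
Similarly, $\Sigma_2$ is a finite union of sets $\langle g\rangle\,y\,\mathrm{Stab}(J)$.

Conjugates of convex subgroups are convex. By (F3) and Step 1, both $\Sigma_1$ and $\Sigma_2$ are profinitely closed. Choose a finite-index subgroup $L_1\lhd\Gamma$, contained in $\Gamma_0$, that misses them.

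Put $\mathcal J=L_1J$ and $\mathcal J'=L_1J'=g^k\mathcal J$. Then:

- **(i)** no hyperplane meets both a member of $\mathcal J$ and a member of $\mathcal J'$;
- **(ii)** every member of $\mathcal J$ that crosses $\gamma$ belongs to $\langle g\rangle J$.

By (i), $\mathcal J\cap\mathcal J'=\emptyset$. Moreover, no two members of $\mathcal J\cup\mathcal J'$ cross, by (i) and because hyperplanes embed in $\Gamma_0\backslash X$.

*Step 3: a map to a circle.* For a vertex $y$, let $\Phi(y)\in(\mathbb Z/2)^2$ record the parities of the numbers of hyperplanes in $\mathcal J$ and in $\mathcal J'$ that separate $o$ from $y$. Regard $(\mathbb Z/2)^2$ as the vertex set of a 4-cycle $C$, with edges joining vertices that differ in one coordinate.

Each cube is crossed by at most one member of $\mathcal J\cup\mathcal J'$. So $\Phi$ extends to a map $X\to C$ which, on each cube, is constant or is a coordinate projection onto an edge. Since $X$ is simply connected, this map lifts to $\widetilde\Phi:X\to\mathbb R$, taking vertices to integers.

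Parallel oriented edges have the same $\widetilde\Phi$-increment. Let $w(h)$ be half the increment along any edge entering the half-space $h$. Then
$$w(c(x,y))=\widetilde\Phi(y)-\widetilde\Phi(x).$$

For $x\in L_1$ and every vertex $y$, we have $\Phi(xy)=\Phi(xo)+\Phi(y)$. In particular, $x\mapsto\Phi(xo)$ is a homomorphism $L_1\to(\mathbb Z/2)^2$. Let $L$ be the normal core in $\Gamma$ of its kernel. For $x\in L$ we have $\Phi\circ x=\Phi$, so $\widetilde\Phi\circ x-\widetilde\Phi$ is constant. Thus $w$ is $L$-invariant, and
$$\chi(x)=\widetilde\Phi(xy)-\widetilde\Phi(y)\qquad\text{for all $x\in L$ and all vertices }y. \tag{4}$$

*Step 4: evaluating $\chi$.* Let $I$ be a hyperplane. By (i), one coordinate of $\Phi$ is constant on the carrier of $I$. So the carrier maps into a single edge of $C$, and $\widetilde\Phi$ is bounded on it. By (4), the homomorphism $\chi$ is bounded on $L\cap\mathrm{Stab}(I)$, and hence vanishes there.

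Since $L_1$ is normal of finite index, $\{i:g^iJ\in\mathcal J\}=e\mathbb Z$ for some $e\ge1$. By (ii), the members of $\mathcal J$ crossing $\gamma$ are the $g^iJ$ with $i\in e\mathbb Z$. The members of $\mathcal J'$ crossing $\gamma$ are then those with $i\in k+e\mathbb Z$, which is a different residue class.

So $\gamma$ crosses members of $\mathcal J$ and $\mathcal J'$ alternately. Its image under $\Phi$ travels round $C$ infinitely often without backtracking, and $\widetilde\Phi$ is unbounded on $\gamma$. By (4), $\chi$ does not vanish on $L\cap\langle g\rangle$. ∎

**Proof of Theorem 4.1.** Let $F\subset G$ be a finite set of elements with infinite normal closure in $G$. By (F1) and (F2), the second derived subgroup $G''$ is infinite. By (F2) again, we can choose loxodromic elements $g_1,\dots,g_r\in G$ so that one lies in $G''$ and one lies in the normal closure of each $f\in F$.

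Apply Lemma 4.2 to each $g_i$, obtaining functions $w_i$. Let $L$ be the intersection of the resulting subgroups, and put $G_1=G\cap L$.

*A crystallographic quotient.* Let $V_0=\mathbb Q[L\backslash\mathcal H]$. This is a finite-dimensional permutation module, with its standard invariant inner product. Let $b:G\to V_0$ be the image of the derivation $\delta$. Since $G_1$ acts trivially on $V_0$, the map $b$ is a homomorphism on $G_1$, and
$$b(xyx^{-1})=x\,b(y)\qquad(x\in G,\ y\in G_1).$$
It follows that the subspaces
$$U=\mathrm{span}\bigcup_{h\in\mathcal H}b\big(G_1\cap\mathrm{Stab}(h)\big)\quad\subset\quad U'=\mathrm{span}\,b(G_1)$$
are $G$-invariant.

Put $V=U'\cap U^\perp$. Let $\lambda:\mathbb Z\mathcal H\to V$ be the natural map to $V_0$ followed by orthogonal projection. It is $G$-equivariant. So $G$ acts affinely on $V$, with $x$ acting as
$$v\mapsto xv+\lambda\delta(x).$$
Let $\pi:G\to Q$ be the resulting epimorphism onto a group of affine maps, and put $N=\ker\pi$.

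The group $\pi(G_1)$ is a finitely generated group of translations whose vectors span $V$. An element $y\in G_1$ lies in $N$ if and only if $b(y)\in U$. In particular,
$$\pi(\mathrm{Stab}_G(h))\text{ is finite for every }h\in\mathcal H. \tag{5}$$

Each $w_i$ is a linear functional on $V_0$ that vanishes on $U$. It is non-zero on $b(g_i^j)$ whenever $j\neq0$ and $g_i^j\in L$. Hence each $\pi(g_i)$ has infinite order, and so $F\cap N=\emptyset$.

In a basis of its translation lattice, $Q$ is a crystallographic group. Also $Q''\ne1$. Affine groups in dimension one are metabelian, so $\dim V\ge2$.

*A derivation that is non-zero on $N$.* Let $M=\mathbb Z[N\backslash\mathcal H]$, which is a $Q$-module, and let $\bar\delta:G\to M$ be the image of $\delta$. Since $N$ acts trivially on $V$, the map $\lambda$ factors through $M$.

Choose $x,y\in G$ such that $u=\pi(x)$ and $v=\pi(y)$ are linearly independent translations. Then $z=xyx^{-1}y^{-1}$ lies in $N$, and
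$$\bar\delta(z)=(1-v)\bar\delta(x)-(1-u)\bar\delta(y).$$
By (5), $\langle u,v\rangle\cong\mathbb Z^2$ acts freely on $N\backslash\mathcal H$. So $M$ is a free module over the unique factorisation domain $\mathbb Z[u^{\pm1},v^{\pm1}]$, in which $1-u$ and $1-v$ are coprime.

Suppose that $\bar\delta(z)=0$. Then $\bar\delta(x)\in(1-u)M$. The linear part of $u$ is trivial, so $\lambda$ kills $(1-u)M$. Hence $\lambda\delta(x)=0$. But $\lambda\delta(x)$ is the translation vector of $u$, a contradiction. Therefore $\bar\delta(z)\ne0$.

Finally, (5) shows that $M$ is a direct sum of modules $\mathbb Z[Q/E]$ with $E$ finite. Each embeds in $\mathbb ZQ$ by $qE\mapsto\sum_{e\in E}qe$. Projecting to a suitable summand gives a derivation $G\to\mathbb ZQ$ that is non-zero at $z\in N$. Theorem C now applies. ∎

## 5. Proof of Theorem A

Write $\partial h$ for the hyperplane bounding a half-space $h$. We use a standard test for loxodromic elements.

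**Lemma 5.1.** *If $gh\subsetneq h$ and no hyperplane crosses both $\partial h$ and $g\,\partial h$, then $g$ is loxodromic on $\mathcal CX$.*

*Proof.* The half-spaces $g^ih$ are strictly nested, so no hyperplane meets two of their boundaries. Consider a path in $\mathcal CX$ from $\partial h$ to $g^n\partial h$. The union of the carriers of its vertices is connected. So each $g^i\partial h$ with $0<i<n$ meets some vertex of the path. The path therefore has at least $n-1$ vertices. ∎

### Hyperbolic groups

Let $G$ be non-elementary, hyperbolic and virtually special. Then $G$ itself acts properly and cocompactly on a CAT(0) cube complex $X$; see [BW] or [Wis, Lemma 7.14]. By passing to the essential core [CS, Proposition 3.5], we may assume that the action is essential. By Agol's theorem [Ag, Theorem 1.1], a finite-index subgroup acts freely with special quotient.

Since $G$ is non-elementary hyperbolic, it fixes no point at infinity, and $X$ is not a product of unbounded complexes. For such an essential action, [CS, Proposition 5.1] gives half-spaces $h'\subsetneq h$ such that no hyperplane crosses both of their boundaries. The Double Skewering Lemma of [CS] gives $g\in G$ with $gh\subsetneq h'$.

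A hyperplane crossing both $\partial h$ and $g\,\partial h$ would also cross $\partial h'$. So $g$ is loxodromic by Lemma 5.1. Theorem 4.1, with $\Gamma=G$, proves part 1.

### Relatively hyperbolic groups

Let $G$ be as in part 2, with peripheral subgroups $P_1,\dots,P_s$. For finite-index subgroups $N_i\lhd P_i$, put
$$\bar G=G/\langle\!\langle N_1,\dots,N_s\rangle\!\rangle.$$
We use two results on such quotients.

- There are finite-index subgroups $\dot P_i\lhd P_i$ such that $\bar G$ is hyperbolic and virtually special whenever $N_i\le\dot P_i$ for all $i$. This is Einstein's relative version [Ei, Theorem 2] of Wise's malnormal special quotient theorem.
- Let $g\in G$ be loxodromic on the relative Cayley graph. Then $g$ has infinite order in $\bar G$ whenever the $N_i$ avoid a certain finite subset of $G\setminus\{1\}$. To see this, add the maximal virtually cyclic subgroup $E(g)$ to the peripheral structure [Os06, Corollary 1.7]. Then apply the Dehn filling theorem [Os07, Theorem 1.1] with trivial filling kernel in $E(g)$.

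The action of $G$ on its relative Cayley graph is acylindrical and has loxodromic elements [Os06, Os16]. Let $F$ be a finite set of elements with infinite normal closure. By (F2), there are loxodromic elements in $G''$ and in the normal closure of each $f\in F$. Choose one in each.

Virtually special groups are residually finite. So we can choose $N_i\le\dot P_i$ such that all the chosen elements have infinite order in $\bar G$. Then the image of each $f\in F$ has infinite normal closure. Also $\bar G''$ is infinite, so $\bar G$ is not virtually cyclic. Part 1 applies to $\bar G$, and pulling back its normal subgroups proves part 2.

### Coxeter groups

Let $W$ be irreducible, of finite rank, and neither finite nor affine. Write $\langle\,,\rangle$ for the Tits form, normalised so that $\langle\alpha,\alpha\rangle=1$ for every root $\alpha$.

The group $W$ acts on the Niblo–Reeves CAT(0) cube complex $Y$ [NR]. Its hyperplanes $J_\alpha=J_{-\alpha}$ correspond equivariantly to the reflections, and each reflection exchanges the two sides of its hyperplane. If $|\langle\alpha,\beta\rangle|>1$, then $J_\alpha$ and $J_\beta$ are disjoint.

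By Haglund and Wise [HW10], a finite-index subgroup $W_0\lhd W$ acts freely on $Y$ with special quotient. This quotient has finitely many hyperplanes, which we call *labels*. It need not be compact, so we enlarge the action.

*A cocompact overgroup.* By [HW08], there is a canonical local isometry from $W_0\backslash Y$ to the Salvetti complex $\mathbb S$ of the crossing graph of the labels. The complex $\mathbb S$ is compact and special, and its oriented edges correspond to the co-oriented labels. So $W/W_0$ acts on $\mathbb S$, and the local isometry is equivariant.

Let $X$ be the universal cover of $\mathbb S$. Let $\Gamma$ be the group of pairs consisting of an element of $W/W_0$ and a lift of its action to $X$. Then $\Gamma$ contains $\pi_1\mathbb S$ with finite index, and satisfies the assumptions of Section 4.

The local isometry lifts to a convex embedding $Y\subset X$. For $w\in W$, exactly one lift of $wW_0$ restricts to $w$ on $Y$. This embeds $W$ in $\Gamma$. By convexity, half-spaces of $Y$ extend uniquely to half-spaces of $X$, and strict inclusions are preserved. Every hyperplane of $X$ has a label, and hyperplanes with the same label do not cross.

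*For any roots $\alpha,\beta$, the function $w\mapsto\langle\alpha,w\beta\rangle$ is unbounded on $W_0$.* Let $\bar V$ be the geometric representation modulo the radical of the form. The form on $\bar V$ is indefinite, since $W$ is neither finite nor affine.

We have $\dim\bar V\ge3$. Indeed, in an indefinite plane any two non-proportional vectors of norm one have product of absolute value greater than one. The simple roots span $\bar V$, and their products have absolute value at most one.

By Benoist and de la Harpe [BH], the image of $W$ is Zariski dense in $\mathrm O(\bar V)$. Hence $W_0$ acts irreducibly on $\bar V$ with unbounded image, and $W$ is not virtually cyclic. The $W_0$-orbits of $\alpha$ and of $\beta$ therefore each span $\bar V$. If the function above were bounded, then every matrix coefficient of $W_0$ would be bounded, a contradiction.

*A loxodromic element.* Let $r_h$ denote the reflection in $\partial h$. Taking complements shows that
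$$h'\subsetneq h\quad\Longrightarrow\quad(r_{h'}r_h)^jh\subsetneq h'\quad\text{for all }j\ge1. \tag{6}$$

We claim that every half-space $h'$ of $Y$ strictly contains a half-space with any prescribed label. By the unboundedness just proved, some hyperplane $I$ with that label is disjoint from $\partial h'$. If $I\subset h'$, one side of $I$ will do. Otherwise, one side $h$ of $I$ strictly contains $h'$. We then apply (6), choosing $j$ so that $(r_{h'}r_h)^j\in W_0$. This proves the claim.

So there is a chain $h_1\supsetneq\dots\supsetneq h_s$, with $s\ge2$, in which every label occurs. By (6), the element $g=r_{h_s}r_{h_1}$ satisfies $gh_1\subsetneq h_s$. A hyperplane of $X$ crossing both $\partial h_1$ and $g\,\partial h_1$ would cross every $\partial h_i$, including one with its own label. This is impossible.

By Lemma 5.1, $g$ is loxodromic on $\mathcal CX$. Since $W$ is finitely presented, Theorem 4.1 proves part 3. ∎

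### Proof of Corollary B

Part 1 is immediate from Theorem A(1).

A lattice in $\mathrm{Isom}(\mathbb H^3)$ is hyperbolic relative to its cusp subgroups. It is virtually special, by Agol [Ag] in the cocompact case and by Wise [Wis] otherwise. It has no non-trivial finite normal subgroup, and it has finitely many conjugacy classes of torsion elements. Apply Theorem A(2), adding to $F$ a representative of each non-trivial torsion class. This gives part 2.

A finitely generated Coxeter group that is not virtually abelian has an irreducible direct factor that is neither finite nor affine. Theorem A(3) applied to that factor gives part 3. ∎
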